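\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cla}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\e}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title{Entropy equals volume growth for Hamiltonian PDEs with Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A version of Pesin's entropy formula is proved for the Gibbs measure of the defocusing nonlinear wave equation on the circle, and for the invariant Gaussian measure of the BBM equation. The Kolmogorov--Sinai entropy equals the exponential rate at which the linearized flow expands volumes, maximized over subspaces of all finite dimensions. The result follows from an entropy formula for maps of Hilbert space which are not quasicompact. In this setting volume growth cannot be replaced by the sum of the positive Lyapunov exponents: we construct such a map with positive entropy and no positive exponent.
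\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}

This paper extends the identity between entropy and volume growth to conservative systems with infinitely many degrees of freedom.

For a $C^2$ diffeomorphism of a compact manifold, the entropy of an invariant measure is at most the sum of its positive Lyapunov exponents \cite{R78}. Equality holds for absolutely continuous measures \cite{P, M81}, and more generally for SRB measures, which it characterizes \cite{LY}.

In infinite dimensions, the Multiplicative Ergodic Theorem (MET) goes back to Ruelle \cite{R82}, Ma\~n\'e \cite{M83} and Thieullen \cite{Th}. Blumenthal \cite{B} derived it on Banach spaces from the maximal $q$-dimensional volume growth $V_q$, and Blumenthal and Young \cite{BY} used volumes of this kind to characterize SRB measures by the entropy formula. See also Li and Shu \cite{LS} for Hilbert spaces, and Luo, Ma and Zhao \cite{LMZ}, who allow zero exponents on Banach spaces. These entropy formulas concern dissipative systems: the essential growth rate of the derivative is negative, so that all but finitely many directions contract.

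Hamiltonian PDEs lie outside this theory. Many of them preserve a Gibbs measure, the analogue of Liouville measure \cite{F, MV, Z, Bo, dS}, and it is natural to ask for its entropy. However, the linearized flow is invertible and nearly isometric at high frequencies. There are infinitely many neutral directions, no spectral gap at zero, and no finite dimensional set carrying the measure. We know of no entropy formula for such an equation in the literature.

We prove one here. The right quantity turns out to be the growth rate of $\sup_q V_q$, where the dimension $q$ is allowed to increase with time. In finite dimensions this rate is the sum of the positive exponents, and it appears in this form in the work of Kozlovski \cite{Ko} and Burguet \cite{Bu}. In our setting it can be strictly larger, and then it is volume growth, and not the Lyapunov spectrum, which gives the entropy.

The proof uses no invariant manifolds. For the upper bound we track an orbit through a Gaussian channel, in the spirit of the information theory of the Kalman filter \cite{MN}. For the lower bound we find a finite dimensional slice of the phase space which carries almost all of the volume growth, and apply the area formula to it. Multiplicities in that formula are bounded by covering sets of nearby orbits at doubly exponential scales, according to the singular values of the linearized orbit equation. In finite dimensions this covering method was used to bound local entropy by Luo and Yang and by Tang and Li; see \cite{TL} and reference [20] therein. Our regularity hypothesis is a two-point condition similar to that of Bru\`e, Colombo and Johansson \cite{BCJ}, who treat non-smooth maps of finite dimensional tori. The weights in Section 2 are modeled on quasicentral approximate units \cite{V}.

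In the remainder of this section we state the results. Section 2 contains the linear theory, Section 3 the proof of the general formula, and Section 4 the application to PDEs. Two complements are proved in the appendices.

\subsection{Statement of Results}

\subsubsection{Total Volume Growth}

For a bounded operator $T$ between Hilbert spaces, let $V_q(T)$ be the supremum of $|\det(T|E)|$ over $q$-dimensional subspaces $E$, with $V_0 = 1$. This is the product of the first $q$ singular values $s_1(T) \geq s_2(T) \geq \cdots$. We define
\[
\Omega(T) = \log \sup_{q \geq 0} V_q(T) = \sum_{i \geq 1} \log^+ s_i(T) \in [0, \infty].
\]
Let $T^n_x = T_{f^{n-1}x} \cdots T_x$ be a cocycle over a measure preserving system $(X, \mu, f)$, with $\Omega(T_x)$ integrable. By Kingman's theorem the limits
\[
l_q(x) = \lim_{n \to \infty} \frac1n \log V_q(T^n_x), \qquad l_*(x) = \lim_{n \to \infty} \frac1n \Omega(T^n_x)
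\]
exist almost surely, and $\int l_* \, d\mu = \lim_n \frac1n \int \Omega(T^n_x) \, d\mu$. As in \cite{B}, the Lyapunov exponents are the increments of $q \mapsto l_q$. The sum of the positive ones is therefore $\sup_q l_q \leq l_*$.

\subsubsection{The Wave and BBM Equations}

Let $\T = \R / 2\pi\mathbb{Z}$, with coordinate $\xi$, and put $\omega = (1 - \partial_\xi^2)^{1/2}$. We consider real solutions of
\begin{align}
u_{tt} - u_{\xi\xi} + u + g(u) &= 0, \label{eq:NLW} \\
u_t + u_\xi - u_{\xi\xi t} + u u_\xi &= 0. \label{eq:BBM}
\end{align}
In \eqref{eq:NLW}, $g = G'$ is an odd polynomial of degree $p$ with nonnegative coefficients, and $G(0) = 0$. The case $g(u) = u^3$ is the $\phi^4$ equation.

For \eqref{eq:NLW} let $Z^a = H^a \times H^{a-1}$, with squared norm $\|\omega^a u\|_{L^2}^2 + \|\omega^{a-1} u_t\|_{L^2}^2$. For \eqref{eq:BBM} let $Z^a$ be the mean zero subspace of $H^a$, with norm $\|\omega^a u\|_{L^2}$. Let $\gamma$ be the Gaussian measure with Cameron--Martin space $Z^1$; it is carried by $Z^s$ for each $s < 1/2$. The Gibbs measure is
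\[
d\mu = \text{const} \cdot e^{-\int_\T G(u) \, d\xi} \, d\gamma \ \text{ for \eqref{eq:NLW}}, \qquad \mu = \gamma \ \text{ for \eqref{eq:BBM}}.
\]
We use the following known fact: for $\mu$-almost every initial condition there is a unique global solution, and the resulting flow $\Phi_t$ preserves $\mu$. See \cite{F, MV, Z} for \eqref{eq:NLW} and \cite{dS} for \eqref{eq:BBM}. We write $D\Phi_t(x)$ for the solution operator of the equation linearized along the orbit of $x$.

\begin{thm}\label{thm:PDE}
Fix $s \in [0.47, 1/2)$ and regard $D\Phi_t(x)$ as an operator on $Z^s$. For each of \eqref{eq:NLW} and \eqref{eq:BBM}, the entropy of the Gibbs measure is finite, and
\[
h_\mu(\Phi_1) = \lim_{n \to \infty} \frac1n \int \log \sup_{q \geq 0} V_q\big(D\Phi_n(x)\big) \, d\mu(x).
\]
\end{thm}

In particular, a positive Lyapunov exponent on a set of positive measure implies positive entropy. The formula also transfers lower bounds from finite dimensional approximations to the PDE. Let $P_N$ be the projection to frequencies $|k| \leq N$.

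\begin{cor}\label{cor:Galerkin}
Let $h_N$ be the entropy of the time-one map of the Galerkin system $u_{tt} + \omega^2 u + P_N g(u) = 0$, $u = P_N u$, with respect to its Gibbs measure. Then the flow of \eqref{eq:NLW} satisfies $h_\mu(\Phi_1) \geq \limsup_{N \to \infty} h_N$.
\end{cor}

\subsubsection{Statement of the General Entropy Formula}

Let $H$ be a real Hilbert space with orthonormal basis $(e_j)_{j \geq 1}$. Let $\omega e_j = \omega_j e_j$, where $\omega_j \geq 1$ and $\omega_j / j$ is bounded above and away from zero, and write $|v|_a = |\omega^a v|$. Fix $\sigma \in (0, 1/6]$ and $\alpha \in (0, 1]$, and put
\[
\kappa = \tfrac12 + 3\sigma, \qquad \Theta = \omega^{-2\kappa}, \qquad \text{so that } \Tr \Theta < \infty.
\]
Let $X \subset H$ be a Borel set, $f : X \to X$ a Borel map preserving a probability measure $\mu$, and $x \mapsto T_x \in L(H)$ a strongly measurable map. We assume that for each $L \in \N$ there is a Borel function $\Gamma_L : X \to [1, \infty)$, with finite moments of all orders, such that for all $x, x' \in X$ and $v \in H$:
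\begin{enumerate}
\item[(H1)] $|x| \leq \Gamma_L(x)$;
\item[(H2)] $|T^L_x v|_a^2 \leq |v|_a^2 + \Gamma_L(x)^2 |v|_{a - \kappa}^2$ for $a = 0$ and for $a = -\sigma$;
\item[(H3)] $|f^L x' - f^L x - T^L_x(x' - x)|_\kappa \leq \Gamma_L(x) \Gamma_L(x') \, |x' - x|_{-\kappa}^{1 + \alpha}$.
\end{enumerate}
Thus $T$ is the derivative of $f$, it expands high frequencies very little, and the nonlinear remainder is smoothing. No contraction or invertibility is assumed. Absolute continuity is formulated as follows.
\begin{enumerate}
\item[(H4)] In the coordinates $(e_j)$, $\mu$ is absolutely continuous with respect to a product $\gamma = \bigotimes_j \gamma_j$ of probability measures on $\R$, where $\gamma_j$ has density at most $(2j)^b$ for some fixed $b \geq 0$.
\end{enumerate}

\begin{thm}\label{thm:main}
Under {\rm (H1)--(H3)} we have $h_\mu(f) \leq \int l_* \, d\mu < \infty$. If {\rm (H4)} holds as well, then
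\[
h_\mu(f) = \int l_* \, d\mu.
\]
\end{thm}

The classical forms of Pesin's formula and of Ruelle's inequality are both false in this class.

\begin{thm}\label{thm:example}
There is a system satisfying {\rm (H1)--(H4)} for which $h_\mu(f) > 0$, although $\frac1n \log \|T^n_x\| \to 0$ almost surely.
\end{thm}

We do not decide whether the entropy in Theorem \ref{thm:PDE} is positive, nor whether $l_* = \sup_q l_q$ for those two equations.

\subsection{Notation}

\begin{enumerate}
\item $\|S\|_2$ is the Hilbert--Schmidt norm. When it is finite, $F(S) = \frac12 \log \det(1 + S^* S)$.
\item For a self-adjoint operator $S$, we write $S \vee 1 = 1 + (S - 1)_+$.
\item $S_{JI}$ is the submatrix of $S$ with rows $J$ and columns $I$. The empty determinant is $1$.
\item $H(\cdot)$, $I(\cdot\,;\cdot)$ and $\KL$ denote Shannon entropy, mutual information and relative entropy.
\item In Sections 2 and 3, constants $C, C_0, C_1, \dots$ depend only on $\sigma, \alpha, b$ and the sequence $(\omega_j)$. In particular they do not depend on $f$ or $\Gamma_L$.
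\end{enumerate}

\section{Volume Growth along Linearized Orbits}

In this section there is no nonlinear map. We first record some volume inequalities. We then show that the total volume growth of a long product is captured by a single minor, chosen from a small family.

\subsection{Volume Inequalities}

\begin{lem}\label{lem:basic}
Let $T, T'$ be bounded, $S$ Hilbert--Schmidt, and $A, B \geq 0$ trace class.
\begin{enumerate}
\item $\Omega(T'T) \leq \Omega(T') + \Omega(T)$, \ $F(ST) \leq F(S) + \Omega(T)$, and $\Omega(S) \leq F(S)$.
\item $\log\det(1 + A + B) \leq \log\det(1 + A) + \Tr B$.
\item If $T^*T \leq 1 + A$ or $TT^* \leq 1 + A$, then $2\Omega(T) \leq \log\det(1 + A)$. Whenever $\Omega(T) < \infty$, we have $2\Omega(T) = \log\det(T^*T \vee 1) = \log\det(TT^* \vee 1)$.
\item In orthonormal bases, $e^{2F(S)} = \sum_{|I| = |J| < \infty} |\det S_{JI}|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
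On the full exterior algebra, $e^{\Omega(T)}$ is the operator norm of the map induced by $T$, and $e^{F(S)}$ is the Hilbert--Schmidt norm of the map induced by $S$; see \cite{S}. This gives Items 1 and 4. Item 2 is concavity of $\log\det$, and Item 3 is the min-max principle.
\end{proof}

Below, $T_0, \dots, T_{n-1} \in L(H)$ and $T^k = T_{k-1} \cdots T_0$.

\begin{lem}\label{lem:io}
Let $B, B'$ be Hilbert--Schmidt operators on $H$. Define $R : H^n \to H^n$ by
\[
R(v_0, \beta_0, \dots, \beta_{n-2}) = (B' v_0, \dots, B' v_{n-1}), \qquad \text{where } v_{k+1} = T_k v_k + B\beta_k.
\]
Then $F(R) \leq \sum_{k < n} \Omega(T_k) + \frac n2 \big(\|B\|_2^2 + \|B'\|_2^2\big)$.
\end{lem}

\begin{proof}
We induct on $n$, the case $n = 1$ being clear. Write $R = (B' v_0, R'M)$, where $R'$ is the operator associated with $T_1, \dots, T_{n-1}$ and $M(v_0, \beta_0, \beta_1, \dots) = (T_0 v_0 + B\beta_0, \beta_1, \dots)$. By Lemma \ref{lem:basic}, $F(R) \leq F(R') + \Omega(M) + \frac12 \|B'\|_2^2$. Since $MM^* = (T_0 T_0^* + BB^*) \oplus 1$, the same lemma gives $\Omega(M) \leq \Omega(T_0) + \frac12 \|B\|_2^2$.
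\end{proof}

The next lemma says that the norm can be weakened at high frequencies with little effect on $\Omega$. For $N \geq 1$ put
\[
W = \big(1 + (\omega/N)^{2\sigma}\big)^{-1/2}, \qquad \tau_N = \tfrac12 \Tr\big((1 - W^2)\Theta\big).
\]
By dominated convergence, $\tau_N \to 0$ as $N \to \infty$.

\begin{lem}\label{lem:weight}
If $T$ satisfies the two inequalities of {\rm (H2)} with a constant $\Gamma$, then $WTW^{-1}$ extends to a bounded operator, and $\Omega(WTW^{-1}) \leq \Omega(T) + \tau_N \Gamma^2$.
\end{lem}

\begin{proof}
Minimizing in each coordinate shows that $|Wv|^2 \leq |v'|^2 + N^{2\sigma} |v''|_{-\sigma}^2$ whenever $v = v' + v''$, with equality for $v' = W^2 v$. Take this optimal splitting and put $y = Wv$. Then $v' = Wy$ and $N^\sigma \omega^{-\sigma} v'' = (1 - W^2)^{1/2} y$. With $S = (T^*T - 1)_+$, we obtain
\[
|WTv|^2 \leq |Tv'|^2 + N^{2\sigma} |Tv''|_{-\sigma}^2 \leq |y|^2 + \langle WSWy, y \rangle + \Gamma^2 \langle (1 - W^2)\Theta y, y \rangle.
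\]
Now apply Lemma \ref{lem:basic}, using $\det(1 + WSW) \leq \det(1 + S) = e^{2\Omega(T)}$.
\end{proof}

\subsection{A Minor Which Carries the Volume Growth}

Fix $d \in \R$, $\Delta > 0$ and $N \geq 1$.

\begin{defn}\label{defn:regular}
The sequence $T_0, \dots, T_{n-1}$ is \emph{regular} if each $T_k$ satisfies the inequalities of (H2) with a constant $\Gamma_k \leq n^{\sigma/8}$, and
\[
\Omega(T^n) \geq nd, \qquad \sum_{k < n} \big(\Omega(T_k) + \tau_N \Gamma_k^2\big) \leq n(d + \Delta).
\]
\end{defn}

Define $A : H \to H^n$ by $Av = (\omega^{-\kappa} T^k v)_{0 \leq k < n}$. Its columns are indexed by $i \in \N$ and its rows by pairs $(k, j)$. For a set $I$ of columns and a set $J$ of rows with $|I| = |J| = m$, put
\[
w_0(I, J) = \prod_{i \in I} i \prod_{(k,j) \in J} j \ \geq m!, \qquad w(I, J) = n^m w_0(I, J).
\]
We call $(I, J)$ \emph{admissible} if $w(I, J) \leq e^{10\Delta n/\sigma}$. Let $C_0 = 21/\sigma$.

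\begin{prop}\label{prop:minor}
For all large $n$, there are at most $e^{C_0 \Delta n}$ admissible pairs, and every regular sequence has an admissible pair with
\begin{equation}\label{eq:minor}
|\det A_{JI}| \geq e^{n(d - C_0\Delta)}.
\end{equation}
\end{prop}

\begin{proof}
Write $w_* = e^{10\Delta n/\sigma}$ and $\Gamma_* = n^{\sigma/8}$. For $n \geq 4$ we have
\[
\sum_{I, J} w^{-2} \leq \sum_{m \geq 0} n^{-2m} \, \frac{2^m}{m!} \, \frac{(2n)^m}{m!} \leq 3,
\]
so there are at most $3w_*^2$ admissible pairs.

Iterating (H2) with $a = 0$ gives $(T^n)^* T^n \leq 1 + \Gamma_*^2 A^* A$. By Lemma \ref{lem:basic},
\begin{equation}\label{eq:sumLower}
\sum_{I, J} \Gamma_*^{2m} |\det A_{JI}|^2 \geq e^{2nd}.
\end{equation}

Next, apply Lemma \ref{lem:io} to the operators $WT_kW^{-1}$, with $B = 0$ and $B' = \Gamma_*^{-1} \omega^{\sigma - \kappa} W^{-1}$. Since $W^{-1} \leq 2\omega^\sigma$, we have $n\|B'\|_2^2 = o(n)$. The resulting matrix is obtained from $A$ by multiplying row $(k, j)$ by $\Gamma_*^{-1}\omega_j^\sigma$ and column $i$ by a factor at least $(\omega_i/N)^\sigma$. By Lemma \ref{lem:weight}, there is $c_N > 0$ with
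\[
\sum_{I, J} \Gamma_*^{-2m} c_N^m \, w_0^{2\sigma} |\det A_{JI}|^2 \leq e^{2n(d + \Delta) + o(n)}.
\]
Moreover $\Gamma_*^{4m} c_N^{-m} w_0^{-\sigma} \leq \big((c_N^{-1/\sigma}\sqrt n)^m / m!\big)^\sigma \leq e^{O(\sqrt n)}$, uniformly in $m$. Hence
\[
\sum_{I, J} \Gamma_*^{2m} w_0^\sigma |\det A_{JI}|^2 \leq e^{2n(d + \Delta) + o(n)}.
\]
For large $n$, the pairs with $w_0^\sigma > e^{3\Delta n}$ therefore contribute at most $\frac12 e^{2nd}$ to \eqref{eq:sumLower}. All other pairs are admissible, because $n^{m/2} \leq m! \, e^{\sqrt n}$ implies $w \leq w_0^3 e^{2\sqrt n}$. An admissible pair has $\Gamma_*^m \leq w_*$, so one of them satisfies $|\det A_{JI}|^2 \geq e^{2nd} / (6w_*^4)$.
\end{proof}

\subsection{The Associated Boundary Value Problem}

Take a regular sequence and an admissible pair satisfying \eqref{eq:minor}. Let $E_I = \langle e_i : i \in I \rangle$, and let $\Pi_J : H^n \to \R^J$ be the coordinate projection. For a sequence $v_0, \dots, v_{n-1}$ write $\bar v = (\omega^{-\kappa} v_k)_{k < n} \in H^n$. Since $\det A_{JI} \neq 0$, for each $\beta \in H^{n-1}$ the problem
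\begin{equation}\label{eq:BVP}
v_{k+1} = T_k v_k + \omega^{-\kappa}\beta_k, \qquad v_0 \in E_I, \qquad \Pi_J \bar v = 0
\end{equation}
has a unique solution. It defines a compact operator $K\beta = \bar v$, which we now show has few large singular values.

\begin{lem}\label{lem:BVP}
Fix $\e \in (0, 1]$ with $\e^2 \Tr\Theta \leq \Delta$. For all large $n$,
\[
\sum_i \log^+\big(\e^2 s_i(K)\big) \leq (C_0 + 3)\Delta n.
\]
\end{lem}

\begin{proof}
Let $R$ be the operator of Lemma \ref{lem:io} with $B = B' = \e\omega^{-\kappa}$, so that $\Omega(R) \leq n(d + 2\Delta)$. Let $S\beta \in E_I$ be the initial value of the solution of \eqref{eq:BVP}. Then
\[
R(v_0 + \e S\beta, \beta) = \e A v_0 + \e^2 K\beta.
\]
Let $Y$ be the span of the first $r$ right singular vectors of $K$. The shear $(v_0, \beta) \mapsto (v_0 + \e S\beta, \beta)$ preserves volume on $E_I \oplus Y$, and $KY \subset \ker\Pi_J$. Computing the volume of the image as base times height, we get
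\[
V_{m+r}(R) \geq \e^m |\det A_{JI}| \prod_{i \leq r} \e^2 s_i(K).
\]
Admissibility gives $m \log n \leq C_0\Delta n$, so $m\log(1/\e) \leq \Delta n$ for large $n$. Use \eqref{eq:minor} and maximize over $r$.
\end{proof}

\section{Entropy for Maps of Hilbert Space}

Here we prove Theorem \ref{thm:main}. We state two one-step estimates, deduce the theorem from them, and then prove them in turn.

\subsection{Proof of Theorem \ref{thm:main}}

The two propositions below use (H1)--(H3) only for $L = 1$. We write $\Gamma = \Gamma_1$, and may assume that $\Gamma$ takes integer values. By (H2), $\Omega(T_x) \leq \frac12 \Gamma(x)^2 \Tr\Theta$ is integrable.

\begin{prop}\label{prop:upper}
$h_\mu(f) \leq \int \Omega(T_x) \, d\mu$.
\end{prop}

\begin{prop}\label{prop:lower}
If {\rm (H4)} holds, then $h_\mu(f) \geq \int l_* \, d\mu - C\int \big(\Omega(T_x) - l_*(x)\big) \, d\mu$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} from Propositions \ref{prop:upper} and \ref{prop:lower}]
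Apply the propositions to $f^L$ and divide by $L$. The constant $C$ does not depend on $L$, and $\frac1L \int \Omega(T^L_x) \, d\mu \to \int l_* \, d\mu$.
\end{proof}

Both proofs use the following partitions. Let $P = 9/\alpha$, and write $x_k = f^k x$.

\begin{lem}\label{lem:partition}
For $\delta \in (0, 1)$ there is a countable Borel partition $\Pc_\delta$ of $X$, of finite entropy, with the following properties. The function $\Gamma$ is constant on each cell, and $\Gamma(x)^2 |x - x'|_{-\kappa}^\alpha \leq \delta$ for $x, x'$ in the same cell. The set $\{\Gamma = t\}$ contains at most $\exp(C_1 (t/\delta)^P)$ cells, where $C_1 \geq 1$.
\end{lem}

\begin{proof}
Let $r \leq 1 \leq t$. On the ball $\{|x| \leq t\}$, discarding all but the first $C(t/r)^2$ coordinates causes an error at most $r/4$ in $|\cdot|_{-\kappa}$. Hence this ball is covered by $\exp(C(t/r)^3)$ sets of $|\cdot|_{-\kappa}$-diameter at most $r$. Use this on $\{\Gamma = t\}$ with $r = (\delta/t^2)^{1/\alpha}$. The entropy is finite because $\Gamma^P$ is integrable.
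\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}

Fix $\e \in (0, 1)$ and a finite Borel partition. Let $\Pc$ be its join with $\Pc_{\e/4}$ and with the partition by the value of $\lfloor \Omega(T_x)/\e \rfloor$. Then $\Pc$ has finite entropy, and it suffices to show
\begin{equation}\label{eq:upperGoal}
h_\mu(f, \Pc) \leq a := \int \Omega(T_x) \, d\mu + \e(2 + \Tr\Theta).
\end{equation}

\step{Tracking the orbit.} Fix $\theta > 0$. Let $x$ have law $\mu$, and let $c_k$ be the cell of $\Pc$ containing $x_k$. We define random approximations $y_k \in H$ to $x_k$, starting with $y_0 = 0$, and write $r_k = x_k - y_k$.

In each cell fix a sequence which is dense for $|\cdot|_{-\kappa}$. Let $z_k$ be the first point of the sequence in $c_k$ whose distance to $y_k$ is within $\sqrt\theta$ of the infimum. Then $|x_k - z_k|_{-\kappa} \leq 2|r_k|_{-\kappa} + \sqrt\theta$. Put $T = T_{z_k}$ and $p_k = f(z_k) + T(y_k - z_k)$. By (H3),
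\begin{equation}\label{eq:innovation}
w := x_{k+1} - p_k = Tr_k + b_k, \qquad |b_k|_\kappa^2 \leq \tfrac12 \e^2 |r_k|_{-\kappa}^2 + \tfrac18 \e^2\theta.
\end{equation}
Let $Q = 1 + \e\Theta$ and $\Sigma = (TT^* \vee 1) + \e\Theta$. The operator $\Sigma - Q^{-1}$ is positive and trace class. Let $\nu$ be the centered Gaussian measure on $H$ with covariance $\theta(\Sigma - Q^{-1})$. Note that $p_k$ and $\nu$ depend only on $(y_k, c_k)$. We set $y_{k+1} = p_k + \zeta$, where, given $x$ and all earlier choices, $\zeta$ has the law
\[
\nu_w(d\zeta) = \mathcal{Z}^{-1} \exp\Big(-\frac{\langle Q(w - \zeta), w - \zeta \rangle}{2\theta}\Big) \nu(d\zeta).
\]
Thus $r_{k+1} = w - \zeta$.

\step{The cost of one step.} The Gaussian integral $\mathcal Z$ equals $(\det Q \det\Sigma)^{-1/2} \exp(-\langle \Sigma^{-1}w, w \rangle / 2\theta)$. By Lemma \ref{lem:basic} and the choice of $\Pc$,
\[
\tfrac12 \log(\det Q \det\Sigma) \leq \Omega(T_{x_k}) + \e + \e\Tr\Theta.
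\]
Let $M(v, \beta) = Tv + (\e\Theta)^{1/2}\beta$. Then $MM^* \leq \Sigma$, so $M^*\Sigma^{-1}M \leq 1$. It follows that $\langle \Sigma^{-1}w, w \rangle \leq |r_k|^2 + \e^{-1}|b_k|_\kappa^2$. Finally,
\[
\KL(\nu_w \| \nu) + \frac{1}{2\theta} \int \langle Q(w - \zeta), w - \zeta \rangle \, \nu_w(d\zeta) = -\log\mathcal{Z}.
\]
Write $\mathcal{K}_k = \E \KL(\nu_w \| \nu)$ for the expected value at step $k$. Using \eqref{eq:innovation}, we obtain
\[
\mathcal{K}_k + \frac{\E|r_{k+1}|^2 + \e\,\E|r_{k+1}|_{-\kappa}^2}{2\theta} \leq a + \frac{\E|r_k|^2 + \frac\e2\,\E|r_k|_{-\kappa}^2}{2\theta}.
\]
All terms are finite, by induction. Summing over $k$,
\begin{equation}\label{eq:telescope}
\sum_{k=0}^{n-1} \mathcal{K}_k + \frac{\e}{4\theta} \sum_{k=1}^n \E|r_k|_{-\kappa}^2 \leq na + \frac{\E|x|^2}{\theta}.
\end{equation}

\step{Conclusion.} Since $p_k$ and $\nu$ are functions of $(y_k, c_k)$, we have $I(x; y_{k+1} \mid c_0, y_1, \dots, y_k, c_k) \leq \mathcal{K}_k$. The chain rule gives
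\begin{equation}\label{eq:chain}
H(c_0, \dots, c_n) \leq I(x; c_0, y_1, c_1, \dots, y_n, c_n) \leq H(\Pc) + \sum_{k=0}^{n-1} \mathcal{K}_k + \sum_{k=1}^n H(c_k \mid y_k).
\end{equation}
Let $k$ be uniform on $\{1, \dots, n\}$ and independent of everything else, and put $(x', y') = (x_k, y_k)$. The last sum in \eqref{eq:chain} is at most $nH(\Pc(x') \mid y')$. Here $x'$ has law $\mu$, and by \eqref{eq:telescope}, $\E|x' - y'|_{-\kappa}^2 \leq 8a\theta/\e$ for large $n$.

We claim that $H(\Pc(x') \mid y')$ tends to zero with this second moment, uniformly over joint laws with $x' \sim \mu$. Indeed, at an arbitrarily small cost in entropy we may merge all but finitely many cells. Inside the resulting finitely many cells, choose compact sets of total measure close to one. They are at positive $|\cdot|_{-\kappa}$-distance from each other. The set nearest to $y'$ therefore identifies the cell of $x'$ with probability close to one, and Fano's inequality proves the claim.

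Divide \eqref{eq:chain} by $n$, let $n \to \infty$, and then let $\theta \to 0$. This proves \eqref{eq:upperGoal}. \qed

\subsection{Proof of Proposition \ref{prop:lower}}

Let $\overline\Omega$ and $\overline\Gamma$ be the Birkhoff averages of $\Omega(T_x)$ and of $\Gamma^{2P + 4/\alpha}$, respectively. We will show that if $d \in \R$, $\Delta > 0$ and $M < \infty$ satisfy
\begin{equation}\label{eq:piece}
d < l_*, \qquad \overline\Omega < d + \Delta/2, \qquad \overline\Gamma < M \qquad \text{almost surely},
\end{equation}
then $h_\mu(f) \geq d - C\Delta$. This is enough. Indeed, split $X$ into countably many invariant sets on each of which $l_*$, $\overline\Omega$ and $\overline\Gamma$ oscillate by less than $\eta$. The normalized restrictions of $\mu$ satisfy our hypotheses, and they satisfy \eqref{eq:piece} with $d = l_* - O(\eta)$ and $\Delta = 2(\overline\Omega - l_*) + O(\eta)$. Sum over the pieces and let $\eta \to 0$.

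So assume \eqref{eq:piece}. We may also assume $d > C_0\Delta$, since entropy is nonnegative. Choose $N$ with $\tau_N M \leq \Delta/2$, choose $\e$ as in Lemma \ref{lem:BVP}, and put
\[
\delta_0 = \min\Big\{\frac{\e^4}{64}, \ \frac{1}{2C_1\sqrt M}, \ \Delta\Big\}, \qquad \delta_i = \delta_0^{2^i}.
\]
Let $G_n$ be the set of $x$ such that $(T_{x_k})_{k < n}$ is regular with the constants $\Gamma(x_k)$, and
\begin{equation}\label{eq:moment}
\sum_{k < n} \Gamma(x_k)^{2P + 4/\alpha} \leq Mn.
\end{equation}
Then $\mu(G_n) \to 1$, by the ergodic theorems and because $n\,\mu\{\Gamma > n^{\sigma/8}\} \to 0$. We will prove that for all large $n$,
\begin{equation}\label{eq:atom}
\gamma(G_n \cap \mathcal{A}) \leq e^{-n(d - C\Delta)} \qquad \text{for every atom $\mathcal{A}$ of } \Pc^n := \bigvee_{k < n} f^{-k}\Pc_{\delta_0}.
\end{equation}
Granting this, let $G' = G_n \cap \{d\mu/d\gamma \leq t\}$. Conditioning on $G'$ gives
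\[
H_\mu(\Pc^n) \geq \mu(G')\big(n(d - C\Delta) + \log(\mu(G')/t)\big).
\]
Letting $n \to \infty$ and then $t \to \infty$ yields $h_\mu(f) \geq d - C\Delta$.

\step{Sorting the points.} To each $x \in G_n$ assign the first admissible pair $(I, J)$, in some fixed order, which satisfies \eqref{eq:minor}. It is nonempty, as $d > C_0\Delta$. Let $K_x$ be the solution operator of \eqref{eq:BVP}, and let $m_i$ be the number of its singular values exceeding $1/(8\delta_i)$.

A singular value $s > 1/(8\delta_0)$ contributes at most $2\log(8s) \leq 4\log(\e^2 s)$ to $\sum_i m_i \log(1/\delta_i)$. By Lemma \ref{lem:BVP},
\begin{equation}\label{eq:profile}
\sum_{i \geq 0} m_i \log(1/\delta_i) \leq C\Delta n.
\end{equation}
In particular $m_i = O(n)$, and $m_i = 0$ beyond an index of order $\log n$. So there are only $e^{O(\log^2 n)}$ possible sequences $(m_i)$. By Proposition \ref{prop:minor}, it suffices to prove \eqref{eq:atom} for the subset $Z \subset G_n \cap \mathcal{A}$ on which $(I, J)$ and $(m_i)$ take given values.

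Write $\bar x = (\omega^{-\kappa}x_k)_{k < n}$, and define $\varphi(x) = \Pi_J \bar x \in \R^J$. The key point is that $\varphi$ has small multiplicity on slices.

\begin{cla}\label{cla:mult}
If $Y \subset Z$ lies in a translate of $E_I$ and $\varphi$ is constant on $Y$, then $\#Y \leq e^{C\Delta n}$.
\end{cla}

\begin{proof}[Proof of Claim]
The numbers $\Gamma_k = \Gamma(x_k)$ are the same for all $x \in Y$. Call a subset of $Y$ \emph{$\delta$-small} if any two of its points satisfy $\Gamma_k^2 |x_k - x'_k|_{-\kappa}^\alpha \leq \delta$ for all $k < n$. The set $Y$ itself is $\delta_0$-small. Fix $i$, put $\delta = \delta_i$, and consider a $\delta$-small set. We will split it into $\delta^2$-small sets in two stages. Diameters refer to the distance $|\bar x - \bar x'|$ in $H^n$, so initially the diameter is at most $\sqrt n$.

\step{Reducing the diameter.} For $x, x'$ in a $\delta$-small set, put $v_k = x'_k - x_k$. By (H3), $v$ solves \eqref{eq:BVP} for the operators $T_{x_k}$, with $|\beta| \leq \delta|\bar v|$. Hence $\bar v = K_x\beta$ lies within $|\bar v|/8$ of the span of the first $m_i$ left singular vectors of $K_x$. If $m_i = 0$, this forces $x' = x$.

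In general, suppose that the set has diameter at most $\rho$, and fix a point $x$ in it. The ball of radius $\rho$ in that span is covered by $17^{m_i}$ balls of radius $\rho/8$. So the set splits into at most $17^{m_i}$ sets of diameter at most $\rho/2$. Let $P' = 2P + 2/\alpha + 3$. Iterating, we obtain at most $\exp(Cm_i\log(1/\delta))$ sets of diameter at most $\delta^{P'}\sqrt n$.

\step{Correcting the exceptional times.} Take one of these sets and fix a point $x$ in it. For each $x'$ in the set, let
\[
\mathcal{B}(x') = \big\{k < n : 2|x'_k - x_k|_{-\kappa} > (\delta/\Gamma_k)^{2/\alpha}\big\}.
\]
Record $\mathcal{B}(x')$ and, for each $k \in \mathcal{B}(x')$, the cell of $\Pc_{\delta^2}$ containing $x'_k$. Points with the same record form a $\delta^2$-small set.

At time $k$ there are at most $e^{t_k}$ cells to choose from, where $t_k = C_1(\Gamma_k/\delta^2)^P \geq 1$. By the Cauchy--Schwarz inequality and \eqref{eq:moment},
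\[
\sum_{k \in \mathcal{B}(x')} t_k \leq \sum_{k < n} 2t_k (\Gamma_k/\delta)^{2/\alpha} |x'_k - x_k|_{-\kappa} \leq 2C_1\sqrt M \, \delta^3 n \leq \delta^2 n.
\]
In particular $\#\mathcal{B}(x') \leq \delta^2 n$. The number of records is thus at most $e^{\delta^2 n}(e/\delta^2)^{\delta^2 n} \leq e^{2\delta n}$.

\smallskip
Carry out both stages for $i = 0, 1, \dots$, until $m_i = 0$, when the sets are single points. By \eqref{eq:profile},
\[
\log \#Y \leq \sum_i \big(Cm_i\log(1/\delta_i) + 2\delta_i n\big) \leq C\Delta n. \qedhere
\]
\end{proof}

\step{The area formula.} Let $Z'$ be the intersection of $Z$ with a translate of $E_I \cong \R^m$. By (H2), (H3) and induction on $k$, the map $\varphi$ is Lipschitz on $Z'$, and
\[
\varphi(x') - \varphi(x) = A_{JI}(x)(x' - x) + O(|x' - x|^{1 + \alpha}) \qquad \text{for } x, x' \in Z'.
\]
The implied constant may depend on $n$. Any Lipschitz extension of $\varphi$ therefore has derivative $A_{JI}(x)$ at almost every $x \in Z'$.

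By (H1), $\varphi(Z')$ lies in a cube of volume $(2n^{\sigma/8})^m \leq w(I, J) \leq e^{C_0\Delta n}$. The area formula, \eqref{eq:minor} and Claim \ref{cla:mult} give
\[
e^{n(d - C_0\Delta)} \operatorname{Leb}(Z') \leq \int_{\R^J} \#\big(\varphi^{-1}(y) \cap Z'\big) \, dy \leq e^{C\Delta n}.
\]
The density of $\bigotimes_{i \in I}\gamma_i$ is at most $\prod_{i \in I}(2i)^b \leq w(I, J)^b \leq e^{bC_0\Delta n}$. Fubini's theorem now gives $\gamma(Z) \leq e^{-n(d - C\Delta)}$, which proves \eqref{eq:atom}. \qed

\section{The Wave and BBM Equations}

We deduce Theorem \ref{thm:PDE} by checking (H1)--(H4). Write $s = \frac12 - 3\sigma$, so that $0 < \sigma \leq 1/100$, and take $H = Z^s$ with the normalized real Fourier basis. Then $|\cdot|_a$ is the norm of $Z^{s+a}$. In particular $|\cdot|_\kappa$ is the norm of $Z^1$, and $|\cdot|_{-\kappa}$ is that of $Z^{-6\sigma}$. Under $\gamma$ the coordinates are independent Gaussians with standard deviations $\omega_j^{s-1}$, so (H4) holds.

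For \eqref{eq:BBM} we set $g(u) = u^2/2$, so that the equation reads $u_t + \partial_\xi\omega^{-2}(u + g(u)) = 0$. Fix $L \in \N$. In this section constants may depend on $L$, $g$ and $\sigma$. H\"older norms are taken on $[0, L] \times \T$ unless a time $t$ is specified. For a function $U$ on $[0, L] \times \T$, put
\[
\mathcal{N}(U) = \int_0^L \|U(t)\|_{L^1} \, dt \ \text{ for \eqref{eq:NLW}}, \qquad \mathcal{N}(U) = \int_0^L \|U(t)\|_{C^{1/3}(\T)} \, dt \ \text{ for \eqref{eq:BBM}}.
\]

\subsection{Moment Bounds}

\begin{lem}\label{lem:moments}
Let $u$ be the solution with data $x \sim \mu$. Then $|x|$ and $\|u\|_{C^\beta}$, for each $\beta < 1/2$, have finite moments of all orders. Moreover, $\E\exp(\lambda\mathcal{N}(g'(u))) < \infty$ for every $\lambda > 0$.
\end{lem}

\begin{proof}
Let $u^0$ be the solution with the same data and $g = 0$. Under $\gamma$ it is a Gaussian field with $\E|u^0(t, \xi) - u^0(t', \xi')|^2 \lesssim |t - t'| + |\xi - \xi'|$. Hence $\|u^0\|_{C^\beta}$ and $|x|$ have all moments under $\gamma$, and so under $\mu$, whose density is bounded.

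By Duhamel's formula, $u - u^0$ is bounded in $Z^1$ by $\int_0^L \|g(u(t))\|_{L^2} \, dt$. This has all moments, by invariance of $\mu$. The same is then true of $\sup_t \|\partial_t(u - u^0)\|_{L^2}$; for \eqref{eq:BBM} we use the equation here. These two bounds control $\|u - u^0\|_{C^{1/2}}$.

By Jensen's inequality in $t$ and invariance, the last assertion reduces to exponential moments at time zero. For \eqref{eq:NLW} they are finite because $\lambda|g'| \leq G + C_\lambda$ for each $\lambda$. For \eqref{eq:BBM} they are finite by Fernique's theorem.
\end{proof}

Let $X \subset Z^s$ be the set of data whose solution is global and locally $C^{1/3}$ on $\R \times \T$. It is an invariant Borel set of full measure. We take $f = \Phi_1$ and $T_x = D\Phi_1(x)$.

\subsection{Linear Estimates}

For $U \in C^{1/3}$, consider the equations
\begin{equation}\label{eq:linear}
v_{tt} + \omega^2 v + Uv = \phi, \qquad \text{respectively} \qquad v_t + \partial_\xi\omega^{-2}(v + Uv - \phi) = 0,
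\end{equation}
and write $\mathbf{v} = (v, v_t)$, respectively $\mathbf{v} = v$. Recall that multiplication by a function in $C^{1/3}(\T)$ is bounded on $H^{-\rho}$ for $0 \leq \rho < 1/3$.

\begin{lem}\label{lem:linear}
Let $0 \leq \rho \leq 7\sigma$ and $\Gamma_U = C(1 + \|U\|_{C^{1/3}})^2 e^{C\mathcal{N}(U)}$. For $t \in [0, L]$:
\begin{enumerate}
\item if $\phi = 0$, then $\|\mathbf{v}(t)\|_{Z^{-\rho}} \leq \Gamma_U \|\mathbf{v}(0)\|_{Z^{-\rho}}$;
\item if $\mathbf{v}(0) = 0$, then $\|\mathbf{v}(t)\|_{Z^1} \leq \Gamma_U \|\phi\|_{L^1_t L^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For BBM both items follow from Gronwall's inequality. For the wave equation, first let $\mathbf{v}(0) = 0$ and $\phi \in L^1_t H^{-\rho}$. Write $v = v^0 + v^1$, where $v^0$ solves the same problem with $U = 0$. Then $\mathbf{v}^0$ is bounded in $Z^{1-\rho}$, and $v^0$ in $L^\infty$, by $C\|\phi\|_{L^1_t H^{-\rho}}$. Since $(\partial_t^2 - \partial_\xi^2)v^1 = -v^1 - Uv$, d'Alembert's formula gives
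\[
\|v^1(t)\|_\infty \leq C\int_0^t \big(1 + \|U(t')\|_{L^1}\big)\big(\|v^0(t')\|_\infty + \|v^1(t')\|_\infty\big) \, dt'.
\]
By Gronwall's inequality, $\|v\|_\infty \leq Ce^{C\mathcal{N}(U)}\|\phi\|_{L^1_t H^{-\rho}}$. Also $\|\mathbf{v}^1(t)\|_{Z^1} \leq C\|U\|_\infty\|v\|_\infty$. Therefore
\[
\|\mathbf{v}(t)\|_{Z^{1-\rho}} \leq C(1 + \|U\|_\infty)e^{C\mathcal{N}(U)}\|\phi\|_{L^1_t H^{-\rho}}.
\]
Item 2 is the case $\rho = 0$. For Item 1, subtract the free solution $v^{\rm free}$ with the same data, and apply this bound with $\phi = -Uv^{\rm free}$.
\end{proof}

Counting derivatives is not enough for (H2): it falls short by $6\sigma$. The missing gain comes from the following cancellation.

\begin{lem}\label{lem:bilinear}
Let $\rho \in \{6\sigma, 7\sigma\}$, $a = \kappa - \rho$, and $\partial \in \{\partial_t, \partial_\xi\}$. For $v \in C_t H^1 \cap C^1_t L^2$ and any interval $\mathcal{I} \subset [0, L]$,
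\[
\Big|\int_{\mathcal{I}} \langle \omega^{2a-2}\partial v, Uv \rangle \, dt\Big| \leq C\|U\|_{C^{1/3}} \sup_{t \in \mathcal{I}}\big(\|v\|_{H^{-\rho}} + \|\partial v\|_{H^{-1-\rho}}\big)^2.
\]
\end{lem}

\begin{proof}
Normalize $\|U\|_{C^{1/3}}$ and the supremum to be $1$, and put $m = \omega^{a-1}$. Since $2a - 2 \leq -1 - \rho$, we have $\|m^2\partial v\|_{L^2} \leq 1$.

Extend $U$ to $\R \times \T$ and take a space-time Littlewood--Paley decomposition $U = \sum U_j$, where $j$ runs over the powers of $2$. Then $U_j$ has spatial frequencies at most $2j$, and $\|U_j\|_\infty \lesssim j^{-1/3}$, $\|\partial U_j\|_\infty \lesssim j$. Fix $j$, let $K = 8j^3$, and put $h = (1 - P_K)v$.

In the difference $\langle m^2\partial v, U_j v \rangle - \langle m^2\partial h, U_j h \rangle$, the factor multiplying $U_j$ can be restricted to frequencies at most $2K$. So this difference is $O(j^{-1/3}K^\rho) = O(j^{-1/3 + 21\sigma})$. Next,
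\[
\langle m^2\partial h, U_j h \rangle = \frac12\int_\T U_j \, \partial\big((mh)^2\big) \, d\xi + \langle m\partial h, [m, U_j]h \rangle.
\]
We have $\|mh\|_{L^2}^2 \lesssim K^{2a - 2 + 2\rho} = K^{-1 + 6\sigma}$. After integration by parts, the time integral of the first term, including any boundary terms, is $O(jK^{-1 + 6\sigma})$.

For the second term, the symbol of $m$ satisfies $|m(k) - m(k')| \lesssim j|k'|^{a-2}$ when $|k'| > K$ and $|k - k'| \leq 2j$. The spatial Fourier coefficients of $U_j$ have $\ell^1$ norm $O(j)$. By Young's inequality, the second term is $O(j^2K^{2a - 2 + 2\rho}) = O(j^{-1 + 18\sigma})$. Since $\sigma \leq 1/100$, all these bounds are summable over dyadic $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:PDE}}

For $x \in X$ with solution $u$, put $R(x) = 1 + |x| + \|u\|_{C^{1/3}}$ and
\[
\Gamma_L(x) = CR(x)^C \exp\big(C\mathcal{N}(g'(u))\big),
\]
with $C$ large. By Lemma \ref{lem:moments} this function has all moments, and (H1) holds.

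\step{Checking (H2).} Let $v$ solve \eqref{eq:linear} with $U = g'(u)$, $\phi = 0$ and data in $Z^1$. Then
\[
\frac{d}{dt}\|\mathbf{v}\|_{Z^a}^2 = -2\langle \omega^{2a-2}v_t, Uv \rangle, \qquad \text{respectively} \qquad \frac{d}{dt}\|\mathbf{v}\|_{Z^a}^2 = 2\langle \omega^{2a-2}v_\xi, Uv \rangle.
\]
The values $a = s$ and $a = s - \sigma$ correspond to $\rho = 6\sigma$ and $\rho = 7\sigma$. Lemmas \ref{lem:linear} and \ref{lem:bilinear} give
\[
\|\mathbf{v}(L)\|_{Z^a}^2 \leq \|\mathbf{v}(0)\|_{Z^a}^2 + C\|U\|_{C^{1/3}}\Gamma_U^2\|\mathbf{v}(0)\|_{Z^{a-\kappa}}^2.
\]
By density, $T^L_x$ is bounded on $H$ and satisfies (H2).

\step{Checking (H3).} Let $u, u'$ be the solutions with data $x, x'$, and put $y = u' - u$. Then $y$ solves \eqref{eq:linear} with $\phi = 0$ and the potential $\bar U = \int_0^1 g'(u + \theta y) \, d\theta$. We have
\[
\mathcal{N}(\bar U) \lesssim 1 + \mathcal{N}(g'(u)) + \mathcal{N}(g'(u')), \qquad \|\bar U\|_{C^{1/3}} \lesssim (R(x)R(x'))^C.
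\]
By Lemma \ref{lem:linear}, $\|y(t)\|_{H^{-6\sigma}} \leq \Gamma_{\bar U}|x' - x|_{-\kappa}$. At each time we interpolate:
\[
\|y\|_{L^2} \lesssim \|y\|_{H^{-6\sigma}}^{5/6}\|y\|_{H^{3/10}}^{1/6}, \qquad \|y\|_{L^\infty} \lesssim \|y\|_{L^2}^{2/5}\|y\|_{C^{1/3}}^{3/5}.
\]
As $C^{1/3} \subset H^{3/10}$, this gives
\[
\|y(t)^2\|_{L^2} \lesssim \big(R(x) + R(x')\big)^{5/6}\big(\Gamma_{\bar U}|x' - x|_{-\kappa}\big)^{7/6}.
\]
Let $v$ solve the equation linearized along $u$, with data $x' - x$. Then $y - v$ solves \eqref{eq:linear} with zero data, $U = g'(u)$ and $\phi = -(g(u') - g(u) - g'(u)y)$. Since $|\phi| \lesssim (R(x)R(x'))^C y^2$, Item 2 of Lemma \ref{lem:linear} gives (H3) with $\alpha = 1/6$.

Theorem \ref{thm:PDE} now follows from Theorem \ref{thm:main}. \qed

\appendix

\section{Proof of Corollary \ref{cor:Galerkin}}

Fix $L$. For $x \sim \gamma$, let $u_N$ be the Galerkin solution with data $P_N x$, and put $U_N = g'(u_N)$. The Galerkin Gibbs measure is the image under $P_N$ of $\rho_N\gamma$, where $\rho_N$ is proportional to $\exp(-\int G(P_N u))$. The densities $\rho_N$ are uniformly bounded and converge in probability to $d\mu/d\gamma > 0$. The proof of Lemma \ref{lem:moments} bounds all moments of $\|u_N\|_{C^{1/3}}$ under $\rho_N\gamma$, uniformly in $N$. In particular these norms are tight under $\gamma$.

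The difference $u_N - P_N u$ has zero data and is forced by $-P_N(g(u_N) - g(u))$. By Gronwall's inequality it tends to zero in $C_t Z^1$, in probability. Also $P_N u \to u$ in $C^{1/3}$, because $u \in C^{2/5}$. Hence $U_N \to U := g'(u)$ in $C^{1/3}$, in probability.

Let $S_N$ be the time-$L$ solution operator on $Z^s$ of $v_{tt} + \omega^2 v + P_N(U_N P_N v) = 0$. It is the orthogonal sum of an isometry and the derivative of the Galerkin flow. Energy surfaces of the Galerkin system are compact, so Ruelle's inequality \cite{R78} gives
\[
Lh_N \leq \int \Omega(S_N)\rho_N \, d\gamma.
\]

By Gronwall's inequality in $Z^{-6\sigma}$ and Lemma \ref{lem:bilinear} applied to $P_N v$, we have $S_N^*S_N - 1 = \omega^{-\kappa}B_N\omega^{-\kappa}$, where $\|B_N\|$ is bounded in terms of $\|U_N\|_{C^{1/3}}$. When $U_N \to U$ in $C^{1/3}$, Duhamel's formula shows that $S_N \to T^L_x$ strongly. Then $B_N$ converges weakly. Since $\omega^{-\kappa}$ is Hilbert--Schmidt, $S_N^*S_N - (T^L_x)^*T^L_x$ tends to zero in trace norm. Thus $\Omega(S_N) \to \Omega(T^L_x)$ in probability.

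Finally, cut $[0, L]$ into intervals of length comparable to $(1 + \|U_N\|_{C^{1/3}})^{-1}$. On each of them the solution operator is bounded on $Z^{-6\sigma}$ by a constant, so by Lemma \ref{lem:bilinear} its value of $\Omega$ is at most $C\|U_N\|_{C^{1/3}}$. Hence $\Omega(S_N) \leq C(1 + \|U_N\|_{C^{1/3}})^2$, and $\Omega(S_N)\rho_N$ is uniformly integrable. We conclude that $\limsup_N h_N \leq \frac1L\int \Omega(T^L_x) \, d\mu$. Let $L \to \infty$ and apply Theorem \ref{thm:PDE}. \qed

\section{Proof of Theorem \ref{thm:example}}

We take infinitely many copies of a chaotic map and advance one copy at each step, in such a way that every individual copy is advanced with frequency zero.

\step{Construction.} Let $\psi$ be a smooth area preserving diffeomorphism of $[-1, 1]^2$ whose top Lyapunov exponent has positive mean $\chi$. Katok's map of the disc \cite{Ka}, extended by the identity, will do. Group the coordinates of $H = \ell^2$ as $(a_i, p_i) \in \R \times \R^2$, $i \geq 1$, and let $\omega = i$ on the $i$-th group. Let $X$ consist of the points with
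\[
i^2|a_i| \in [1, 2], \qquad q_i := i^2 p_i \in [-1, 1]^2,
\]
for which the sign of $a_i$ is not eventually constant. Let $\mu$ be the product of the normalized Lebesgue measures, so that (H4) holds. We call $q_i$ the \emph{content} of site $i$.

Let $j = j(x)$ be the first index with $a_j < 0$. The map $f$ changes the signs of $a_1, \dots, a_j$, applies $\psi$ to the content of site $1$, and then permutes the contents of sites $1, \dots, j + 1$ by a permutation $\pi_j$ chosen below. On the signs $f$ acts as the dyadic odometer, and $f$ preserves $\mu$. Let $T_x$ be the derivative of the map just described, with $j$ held fixed.

\step{The hypotheses.} Let $J_L(x) = \max_{k < L} j(f^k x)$, and note that $\mu\{J_L > t\} \leq L2^{-t}$ for $t \in \N$. On the set of points whose first $J_L$ signs agree with those of $x$, the map $f^L$ is a fixed smooth map of the first $J_L + 1$ groups and is the identity on the rest. Its first two derivatives are bounded by $C_L J_L^C$. Every other point of $X$ is at $|\cdot|_{-\kappa}$-distance at least $J_L^{-3}$ from $x$, and $X$ is bounded for $|\cdot|_\kappa$. Therefore (H1)--(H3) hold with $\alpha = 1$ and $\Gamma_L = C_L J_L^C$, for suitably large constants.

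\step{The permutations.} A \emph{block of order $j$} is a run of $2^j$ steps starting when $a_1, \dots, a_j < 0$, with its last permutation omitted. It consists of a block of order $j - 1$, then $\pi_j$, then another block of order $j - 1$. It involves only sites $1, \dots, j + 1$.

Choose $\pi_j$ inductively so that the content which starts the first half at site $i$ starts the second half at site $i - 1$, modulo $j + 1$. By Pascal's rule, the content starting at site $i$ then receives $\psi$ exactly $\binom{j}{i-1}$ times during a block of order $j$.

Let $n_i$ be the number of times the content starting at site $i$ receives $\psi$ during the first $n$ steps. Then $\sum_i n_i = n$. Apart from its two ends, any orbit segment splits into blocks of order $j$, and $2^{-j}\max_i\binom{j}{i} \to 0$. Hence $\max_i n_i = o(n)$.

\step{Exponents and entropy.} The operator $T^n_x$ is an isometry in the coordinates $a_i$. It maps the plane of $p_i$ to that of some $p_{i'}$ by the matrix $(i/i')^2 D\psi^{n_i}(q_i)$, which is the identity for $i > J_n + 1$. Since $J_n = O(\log n)$ almost surely, $\log\|T^n_x\| = o(n)$.

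On the other hand, the $n_i$ depend only on the signs, and $\E\,\Omega(D\psi^m) \geq m\chi$ for every $m$. Therefore
\[
\int \Omega(T^n_x) \, d\mu \geq n\chi - C\int J_n\log(J_n + 1) \, d\mu = n\chi - o(n).
\]
By Theorem \ref{thm:main}, $h_\mu(f) \geq \chi > 0$. \qed

\begin{thebibliography}{99}

\bibitem{B} A. Blumenthal, \emph{A volume-based approach to the multiplicative ergodic theorem on Banach spaces}, Discrete Contin. Dyn. Syst. 36 (2016), 2377--2403.

\bibitem{BY} A. Blumenthal and L.-S. Young, \emph{Entropy, volume growth and SRB measures for Banach space mappings}, Invent. Math. 207 (2017), 833--893.

\bibitem{Bo} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{BCJ} E. Bru\`e, M. Colombo and C. J. P. Johansson, \emph{Pesin's entropy formula for non-smooth maps and flows}, arXiv:2612.11268.

\bibitem{Bu} D. Burguet, \emph{Entropy of physical measures for $C^\infty$ smooth systems}, arXiv:1812.04308.

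\bibitem{F} L. Friedlander, \emph{An invariant measure for the equation $u_{tt} - u_{xx} + u^3 = 0$}, Comm. Math. Phys. 98 (1985), 1--16.

\bibitem{Ka} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979), 529--547.

\bibitem{Ko} O. S. Kozlovski, \emph{An integral formula for topological entropy of $C^\infty$ maps}, Ergodic Theory Dynam. Systems 18 (1998), 405--424.

\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, I}, Ann. of Math. 122 (1985), 509--539.

\bibitem{LS} Z. Li and L. Shu, \emph{The metric entropy of random dynamical systems in a Hilbert space: characterization of invariant measures satisfying Pesin's entropy formula}, Discrete Contin. Dyn. Syst. 33 (2013), 4123--4155.

\bibitem{LMZ} C. Luo, W. Ma and Y. Zhao, \emph{Characterization of measures satisfying Pesin's entropy formula in Banach spaces}, arXiv:2612.48097.

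\bibitem{M81} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981), 95--102.

\bibitem{M83} R. Ma\~n\'e, \emph{Lyapounov exponents and stable manifolds for compact transformations}, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983, 522--577.

\bibitem{MV} H. P. McKean and K. L. Vaninsky, \emph{Statistical mechanics of nonlinear wave equations}, in Trends and Perspectives in Applied Mathematics, Springer, 1994, 239--264.

\bibitem{MN} S. K. Mitter and N. J. Newton, \emph{Information and entropy flow in the Kalman--Bucy filter}, J. Stat. Phys. 118 (2005), 145--176.

\bibitem{P} Ya. B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), no. 4, 55--114.

\bibitem{R78} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978), 83--87.

\bibitem{R82} D. Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. 115 (1982), 243--290.

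\bibitem{S} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{dS} A.-S. de Suzzoni, \emph{Wave turbulence for the BBM equation: stability of a Gaussian statistics under the flow of BBM}, Comm. Math. Phys. 326 (2014), 773--813.

\bibitem{TL} D. Tang and Z. Li, \emph{The Downarowicz--Newhouse bound for symbolic extension entropy}, arXiv:2612.32212.

\bibitem{Th} P. Thieullen, \emph{Fibr\'es dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987), 49--97.

\bibitem{V} D. Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory 2 (1979), 3--37.

\bibitem{Z} P. E. Zhidkov, \emph{An invariant measure for a nonlinear wave equation}, Nonlinear Anal. 22 (1994), 319--325.

\end{thebibliography}

\end{document}
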